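\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Limit theorems for the critical contact process in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the contact process on $\mathbb Z$ with bounded i.i.d.\ rates at its critical point. For strong disorder we prove that the probability of survival up to time $t$ has order $(\log t)^{-(3-\sqrt5)/2}$, and that the logarithm of the extinction time on $n$ sites, divided by $\sqrt n$, has an explicit nondegenerate limit law. This confirms the critical behavior predicted by Hooyberghs, Igl\'oi and Vanderzande and shows that the critical process dies out. For arbitrary bounded disorder both statements are reduced to the positivity of one constant.
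\end{abstract}

\section{Introduction}

The contact process describes a population living on a row of islands indexed by $\mathbb Z$. Each island is either empty or occupied. The colony on island $x$ disappears at rate $r_x$. Colonization across the edge $\{x,x+1\}$ takes place at rate $\lambda b_x$ in each direction. The numbers $r_x,b_x$ are drawn once and for all and form the environment. We work under

\medskip
\textbf{Hypothesis A:}
\begin{itemize}
\item the pairs $(r_x,b_x)$, $x\in\mathbb Z$, are independent and identically distributed;
\item $r_x,b_x\in[e^{-w},1]$ for some $w<\infty$.
\end{itemize}

Let $\xi_t$ be the set of occupied sites at time $t$ when $\xi_0=\{0\}$. Let $\tau_n$ be the extinction time of the process confined to $\{0,\dots,n-1\}$ and started with all these sites occupied. The measure $\mathbb P$ includes the average over the environment. There is a critical value $\lambda_c$ above which $\xi$ survives with positive probability and below which it dies out. Our subject is the behavior of $\mathbb P(\xi_t\ne\emptyset)$ and $\tau_n$ at $\lambda=\lambda_c$.

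In a constant environment the critical process dies out \cite{BG}. The rigorous work on random environments has dealt with conditions for survival and extinction and with sublinear growth; see Bramson, Durrett and Schonmann \cite{BDS}, Liggett \cite{Li92}, Klein \cite{Kl}, and Newman and Volchan \cite{NV}. Hooyberghs, Igl\'oi and Vanderzande \cite{HIV} studied the critical point by the nonrigorous renormalization method that Fisher \cite{Fi} had developed for quantum spin chains (see the review \cite{IM}). They predicted that, for sufficiently strong disorder,
\begin{equation}\label{pred}
\log\tau_n\text{ has order }\sqrt n,\qquad
\mathbb P(\xi_t\neq\emptyset)\text{ has order }(\log t)^{-\beta},\qquad
\beta=\frac{3-\sqrt5}2 .
\end{equation}
Simulations support this \cite{VD}. We know of no earlier proof of either statement, nor of extinction at $\lambda_c$ in this setting.

We prove (\ref{pred}) in Theorems \ref{T_main} and \ref{T_strong} below. The first theorem attaches to every law satisfying Hypothesis A a constant $\sigma\ge0$, and gives (\ref{pred}) whenever $\sigma>0$. The second shows that $\sigma>0$ for strong disorder. We do not decide whether $\sigma>0$ for weak disorder.

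Working only to logarithmic order is suggested by the work of Vatutin and Liu \cite{VL} on decomposable branching processes, which builds on \cite{VDJS}. There, survival is decided by the number of emigrants from a randomly driven island multiplied by the success probability of one emigrant. Only the logarithms of the two factors matter. Hence crude two-sided estimates suffice, and a logarithmic survival law results from the fluctuations of the associated random walk. In our setting two analogous factors are the lifetime of a favorable region and the rate at which an unfavorable region is crossed, and we estimate them just as crudely. The contact process has no associated random walk given in advance, and our main task is to construct one. The exponent $\beta$ then arises from a Brownian problem solved by Le Doussal, Monthus and Fisher \cite{LMF} and, rigorously, by Cheliotis \cite{Ch}.

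In Section \ref{S_fixed} the environment is fixed. We show there that extinction times and crossing times are described by the descents and ascents of a single potential. In Section \ref{S_random} we prove that at $\lambda_c$ the potential is close to a Brownian motion, and deduce the limit theorems. Section \ref{S_strong} treats strong disorder.

\section{The contact process in a fixed environment}\label{S_fixed}

In this section all rates are deterministic and lie in $[e^{-\Gamma},1]$, where $\Gamma\ge2$. The two rates across an edge are equal. We write $\mathbf P$ and $\mathbf E$ for probability and expectation, and $C,C_1,\dots$ for absolute constants.

We use the graphical construction \cite{Li85}. Sites carry Poisson recovery marks and directed edges carry Poisson arrows. A \emph{path} moves forward in time, may follow arrows, and avoids recovery marks. It \emph{spans} $[s,t]$ in a set of sites if it stays in that set during $[s,t]$. Three standard facts will be used.
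\begin{itemize}
\item Events that increase with the arrows and decrease with the recovery marks are positively correlated (Harris' inequality).
\item Reversing time and all arrows preserves the law of the construction.
\item Two paths that exchange their left-to-right order must meet.
\end{itemize}

Identify the edge $\{x,x+1\}$ with the point $x+\frac12$, and call sites and edges \emph{cells}. An \emph{interval} $I$ is a finite set of consecutive cells, and $|I|$ is their number. A real interval stands for the set of cells it contains. The \emph{ends} of $I$ are the left endpoint of its first edge and the right endpoint of its last edge. A \emph{crossing} of $I$ is a path from one end to the other.

Let $\chi(I)$ be the first $t$ such that $I$ is crossed from left to right during $[0,t]$. By time reversal, the opposite direction gives the same law. Let $\tau(I)$ be the supremum of those $t$ for which some path spans $[0,t]$ in $I$. Both variables depend only on the marks and arrows of the cells of $I$. Put
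\[
A(I)=\log\mathbf E\chi(I),\qquad D(I)=\log\mathbf E\tau(I),\qquad M(I)=\max\{A(I),D(I)\},
\]
with $A(I)=0$ if $I$ has no edge and $D(I)=0$ if $I$ has no site. These functions are nonnegative and increase with $I$.

For $\zeta=\chi(I)$ or $\zeta=\tau(I)$ we have $\mathbf P(\zeta>s+t)\le\mathbf P(\zeta>s)\mathbf P(\zeta>t)$. Therefore
\begin{equation}\label{basic}
\mathbf P(\zeta\le t)\le\frac t{\mathbf E\zeta},\qquad
\mathbf P(\zeta>t)\le\min\Big\{\frac{\mathbf E\zeta}t,\ 2^{1-t/(2\mathbf E\zeta)}\Big\}.
\end{equation}
Prescribing the behavior of each cell during one unit of time gives $\mathbf P(\zeta\le|I|)\ge e^{-C\Gamma|I|}$. Thus
\begin{equation}\label{apriori}
M(I)\le C\Gamma|I|,
\end{equation}
and $M\le\Gamma$ for a single cell.

Suppose that $I$ is crossed in both directions during $[s,t]$. Then any path spanning $[s,t]$ in $I$ is joined within $I$ to any other such path. Indeed, if they do not meet, one stays to the left of the other, and one of the two crossings leads from the first to the second. We call this \emph{linking}.

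Except in Lemma \ref{L_surv}, all intervals of this section lie in a fixed interval with at most $L$ cells, $L\ge2$. Set $\ell=\log(\Gamma L)$. The next three lemmas are rigorous forms of the decimation rules used in \cite{HIV}. The bound on $D(J)+D(K)$ below is also related to the product bounds for extinction times in \cite{SV}.

\begin{lemma}\label{L_product}
If $J$ and $K$ are disjoint subintervals of $I$, then
\[
\max\{A(J)+A(K),\ D(J)+D(K)\}\le A(I)+D(I)+C\ell .
\]
\end{lemma}

\begin{proof}
For the first sum we may assume that $J$ and $K$ contain edges. Put $T=2e^{A(I)}$ and $t=C\Gamma Le^{D(I)}$, with $C$ so large that $\mathbf P(\tau(I)>t)\le e^{-2M(I)}$. Consider a crossing of $I$ that leaves the left end for the last time during $[kt,(k+1)t]$. Either it crosses both $J$ and $K$ during $[kt,(k+2)t]$, or it spans $[(k+1)t,(k+2)t]$ in $I$. By independence and (\ref{basic}),
\[
\tfrac12\le\mathbf P(\chi(I)\le T)\le(T/t+1)(4t^2+1)e^{-A(J)-A(K)}.
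\]
This gives the claim if $t\le T$. If $t>T$, then $A(J)+A(K)\le2A(I)\le A(I)+\log t$.

For the second sum assume that $J$ and $K$ contain sites. Put $T=2e^{D(I)}$ and $t=C\Gamma Le^{A(I)}$. Suppose that for each $0\le k\le T/t$ some path spans $[kt,(k+2)t]$ in $J$ or in $K$, and that $I$ is crossed in both directions during $[(k+1)t,(k+2)t]$. Then $\tau(I)>T$ by linking. Hence
\[
\tfrac12\le(T/t+1)(4t^2+2)e^{-D(J)-D(K)},
\]
and we conclude as before.
\end{proof}

For a cell $z\in I$, let $I^-$ and $I^+$ be the parts of $I$ strictly to the left and to the right of $z$. A site $z$ is an \emph{$A$-cut of level $v\ge0$ with error $e$} if
\begin{equation}\label{cut}
(A(I)-v)^+\le(A(I^-)-v)^++(A(I^+)-v)^++e\qquad\text{for all }I\ni z.
\end{equation}
An edge is a \emph{$D$-cut} if the same holds with $D$ in place of $A$. The inequality is trivial when $I^-$ or $I^+$ is empty.

\begin{lemma}\label{L_Acut}
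If $K$ contains a site and $D(K)\ge v\ge0$, then $K$ contains an $A$-cut of level $v$ with error $C\ell$.
\end{lemma}

\begin{proof}
Put $t=e^v/2$. By (\ref{basic}), $\mathbf P(\tau(K)>t)\ge1/2$. So for some site $z\in K$ a path from $(z,0)$ spans $[0,t]$ in $K$ with probability at least $1/(2L)$. For each $s\le t$ there is then a site $y$ with $\mathbf P((z,0)\to(y,s/2))\ge1/(2L^2)$. By time reversal and independence,
\begin{equation}\label{return}
\mathbf P\big((z,0)\to(z,s)\big)\ge\frac1{4L^4},\qquad 0\le s\le t.
\end{equation}

Let $I\ni z$ and $T^\pm=2\max\{e^{A(I^\pm)},e^v\}$. Assume $T^-\ge T^+$; otherwise cross from right to left. Since $I^+$ is crossed during $[0,T^+]$ with probability at least $1/2$, a union bound shows the following. With probability at least $t/(4T^+)$, some point $(z,s)$ with $0\le s\le t$ is joined to the right end of $I$ before time $t+T^+$. The last such $s$ is a stopping time in reversed time, so the construction before it is unaffected. By (\ref{return}), the point $(z,0)$ is joined to the right end before time $2T^+$ with probability at least $t/(16L^4T^+)$.

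Apply this at the stopping time $\chi(I^-)$. We get $\mathbf P(\chi(I)\le3T^-)\ge t/(32L^4T^+)$. By (\ref{basic}), $A(I)\le\log(T^-T^+/t)+C\ell$, which implies (\ref{cut}).
\end{proof}

\begin{lemma}\label{L_Dcut}
If $K$ contains an edge and $A(K)\ge v\ge0$, then $K$ contains a $D$-cut of level $v$ with error $C\ell^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: a criterion.} Let $h\ge0$ and $t=2e^h$. Suppose that
\begin{equation}\label{block}
\mathbf P\big(\text{no path from }(z,\infty)\times\{0\}\text{ to }(-\infty,z]\times\{s\}\big)\ge e^{-4},\qquad t\le s\le2t .
\end{equation}
We show that $\{z,z+1\}$ is a $D$-cut of level $h$ with error $C$. It is then also a $D$-cut of any level $v\ge h$ with error $C+v-h$.

Let $I$ contain this edge, and put $T^\pm=2\max\{e^{D(I^\pm)},e^h\}$. By time reversal, (\ref{block}) also holds with left and right exchanged, so we may assume $T^-\ge T^+$. Let $\mathcal C^-$ be the space-time set reached within $I^-$ from the sites of $I^-$ at time $0$. With probability at least $1/2$ it ends by time $T^-$. Condition on such a $\mathcal C^-$, and let $s^-$ be the last time at which it contains $z$.

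Similarly, let $\mathcal C^+$ be the set of points joined within $I^+$ to the sites of $I^+$ at a time $U$, and let $s^+$ be the first time at which it contains $z+1$. By time reversal and the pigeonhole principle, there is a deterministic $q\in[0,T^+]$ such that, with probability at least $t/(4T^+)$, the set $\mathcal C^+$ does not extend below time $U-T^+$ and $U-s^+\in[q,q+t]$. Take $U=s^-+q+2t\le4T^-$, and condition on such a $\mathcal C^+$. Then $t\le s^+-s^-\le2t$.

Suppose that a path $\pi$ spans $[-T^-,4T^-]$ in $I$. It cannot be in $\mathcal C^-$ after time $s^-$, for then it could never visit $z$ again and would end by time $T^-$. Consequently it is to the right of $z$ at time $s^-$. Otherwise its current stay in $I^-$ either began before time $0$, or began at $z$ and therefore met the path of $\mathcal C^-$ leading to $(z,s^-)$. In both cases $\pi$ would be in $\mathcal C^-$. In the same way, $\pi$ avoids $\mathcal C^+$ before time $s^+$ and is to the left of $z+1$ at time $s^+$.

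Thus $\pi$ goes from the right of the edge to its left during $[s^-,s^+]$, avoiding $\mathcal C^-\cup\mathcal C^+$. The marks and arrows that do not touch these two sets are unaffected by the conditioning. By (\ref{block}),
\[
\mathbf P(\tau(I)\le5T^-)\ge e^{-4}\,t/(8T^+).
\]
Now (\ref{basic}) gives $D(I)\le\log(T^-T^+/t)+C$, as required.

Every edge satisfies (\ref{block}) with $h=0$, since it suffices that it carries no leftward arrow during $[0,4]$. So from now on we assume $v\ge C_1\ell^2$, with $C_1$ large.

\emph{Step 2: a subinterval that dies before it is crossed.} Let $e_1=C\ell\ge100\ell$ be an error for which Lemma \ref{L_Acut} holds. We claim that there are $K'\subset K$ and $h>0$ with
\begin{equation}\label{margin}
v-C_1\ell^2\le h\le v,\qquad D(K')\le h,\qquad A(K')\ge h+e_1 .
\end{equation}
Try $h=v-5e_1$. On each side of a middle cell of $K$ (this cell included), remove the nearest $A$-cut of level $h$ with error $e_1$, if there is one. This leaves at most three intervals. The outer ones have at most $|K|/2$ cells. The inner one contains no such cut, so it has $D<h$ by Lemma \ref{L_Acut}. By (\ref{cut}), one of the three has $A\ge h+e_1=v-4e_1$.

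If it is the inner one, (\ref{margin}) holds. Otherwise repeat the argument with that outer interval and with $v-4e_1$ in place of $v$. The procedure stops after at most $\log_2L+1$ rounds, which proves the claim.

\emph{Step 3: choice of the edge.} Let $k<k'$ be the ends of $K'$, let $t=2e^h$, and put $\eta=\mathbf P(\chi(K')\le4t)\le8e^{-e_1}$. Let $X$ be the rightmost site reached at time $2t$ from $\{k\}\times[0,2t]$. Let $X'$ be the leftmost site reached at time $2t$ from $\{k'\}\times[0,2t]$.

For $k<x<k'$, denote by $f(x)$ and $f'(x)$ the probabilities that $(x,2t)$ is reached from these two sets. By time reversal, $f'(x)$ is also the probability that $(x,2t)$ is joined to $\{k'\}\times[2t,4t]$. Hence $f(x)f'(x)\le\eta$. If $X'\le X$ and $K'$ is not crossed during $[0,2t]$, then the paths to $X$ and $X'$ meet, so $X$ is reached from both sets. Therefore
\[
\mathbf P(X'\le X)\le2\eta+\sum_x\min\{f(x),f'(x)\}\le2\eta+L\sqrt\eta\le\tfrac14 .
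\]
Let $z$ be an integer median of $X$. Then $k\le z<k'$, $\mathbf P(X\le z)\ge1/2$ and $\mathbf P(X'>z)\ge1/4$.

A path of the kind excluded in (\ref{block}) visits $k$, or visits $k'$, or spans $[0,s]$ in $K'$. The probabilities that there is no path of the first, second and third type are at least
\[
\mathbf P(X\le z)\ge\tfrac12,\qquad\mathbf P(X'>z)\ge\tfrac14,\qquad\mathbf P(\tau(K')\le t)\ge\tfrac12,
\]
where the first bound uses time reversal. Harris' inequality gives (\ref{block}), since $1/16>e^{-4}$.
\end{proof}

The next lemma expresses survival through $A$ and $D$. Here and below $\gamma=0.999$.

\begin{lemma}\label{L_surv}
1) Let $I\ni0$, and let $I^\pm$ be its parts on the two sides of $0$. If $D(I)\le s-g$ and $A(I^\pm)\ge s+g$ with $g>0$, then $\mathbf P(\xi_{e^s}\ne\emptyset)\le3e^{-g}$.

2) Put $s_k=k+k^\gamma/2$, and let $k_0$ exceed a suitable absolute constant. If $0\in I_{k_0}\subset\dots\subset I_R$ and
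\[
A(I_k)+\sqrt k\le s_k\le D(I_k)-\sqrt k,\qquad k_0\le k\le R,
\]
then $\mathbf P(\xi_{e^R}\neq\emptyset)\ge\frac12\exp(-e^{s_{k_0}})$.
\end{lemma}

\begin{proof}
1) Survival requires $\tau(I)\ge e^s$ or a crossing of $I^-$ or $I^+$ by time $e^s$. Apply (\ref{basic}).

2) Put $t_k=e^{s_k}$. Require for every $k$ that a path spans $[0,t_{k+1}]$ in $I_k$, and that $I_k$ is crossed in both directions during $[t_{k-1},t_k]$. By (\ref{basic}) this fails with probability at most $12\sum_{k\ge k_0}e^{-\sqrt k}\le1/2$. If also the origin has no recovery mark before $t_{k_0}$, then linking gives survival up to $t_{R+1}$. Apply Harris' inequality.
\end{proof}

\subsection{The potential}

Fix $\varepsilon=C\ell^2\ge1$ larger than the errors in Lemmas \ref{L_product}--\ref{L_Dcut}. From now on cuts have error $\varepsilon$. These three lemmas are symmetric under the exchange of $A$ with $D$ and of sites with edges, and so is everything in this subsection.

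For $v\ge0$ define
\[
a_v(I)=\max\sum_i\big(A(J_i)-v\big),\qquad d_v(I)=\max\sum_i\big(D(J_i)-v\big),
\]
where the maxima run over all families, possibly empty, of disjoint subintervals $J_i$ of $I$. Put
\[
\Phi_v(I)=a_v(I)-d_v(I).
\]
If $A$ and $D$ were the largest ascent and the largest descent of a function, then $a_v$ and $d_v$ would be its upward and downward truncated variations in the sense of {\L}ochowski \cite{Lo}, and $\Phi_v$ would be its increment up to an error $v$.

Every site is an $A$-cut of level $0$, and every edge is a $D$-cut of level $0$. Hence, for adjacent intervals $J$ and $K$, we have $A(J\cup K)\le A(J)+A(K)+\varepsilon$ and
\begin{equation}\label{sub}
0\le a_v(J\cup K)-a_v(J)-a_v(K)\le v+\varepsilon .
\end{equation}
The same holds for $D$ and $d_v$. In particular,
\begin{equation}\label{add}
|\Phi_v(J\cup K)-\Phi_v(J)-\Phi_v(K)|\le v+\varepsilon .
\end{equation}

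Call $I$ \emph{$(n,u)$-regular} if it is divided into at most $n$ consecutive blocks, each of which is a single cell or has $M\le u$. Subintervals inherit this property. A subinterval with $M>u$ contains the last cell of some block. So a disjoint family of such subintervals has at most $n$ members.

\begin{lemma}\label{L_count}
Let $I$ be $(n,u)$-regular, $I\subset I'$, $\delta>0$ and $v\ge u+\delta$. Then
\begin{equation}\label{count}
d_v(I)-d_{v+\delta}(I)\le a_{v-\delta}(I')-a_v(I')+\delta+7n\varepsilon .
\end{equation}
Suppose in addition that $A(I')>v$, and that every $A$-cut of level $v$ in $I$ divides $I'$ into two parts with $A>v$. Then the term $+\delta$ can be replaced by $-\delta$.
\end{lemma}

\begin{proof}
All cuts in this proof have level $v$ and lie in $I$. Let $z_1$ be the leftmost $A$-cut, and let $z_{i+1}$ be the first $A$-cut after $z_i$ with $A((z_i,z_{i+1}))>v$. This produces $N$ cuts, $0\le N\le n+1$. They divide all $A$-cuts into $N$ groups, the $i$th of which starts with $z_i$. The open interval between two cuts of one group has $A\le v$.

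Removing $z_1,\dots,z_N$ divides $I'$ into pieces $P_0,\dots,P_N$. By (\ref{cut}), $a_v(I')\le\sum_ia_v(P_i)+N\varepsilon$. A piece with $A>v$ satisfies $a_{v-\delta}(P_i)\ge a_v(P_i)+\delta$. All inner pieces are of this kind, so
\begin{equation}\label{alow}
a_{v-\delta}(I')-a_v(I')\ge(N-1)\delta-N\varepsilon .
\end{equation}
Under the additional assumption all $N+1$ pieces have $A>v$, and $N-1$ can be replaced by $N+1$.

Now take an optimal family for $d_v(I)$. Split its members at the first and the last $D$-cut of every block, and discard the parts with $D\le v$. This leaves intervals $K_1<\dots<K_m$, $m\le n$, with
\[
\sum_j\big(D(K_j)-v\big)\ge d_v(I)-2n\varepsilon .
\]
No $K_j$ contains a $D$-cut, since it would then lie strictly inside a block and have $D\le u$. So $A(K_j)\le v$ by Lemma \ref{L_Dcut}. By Lemma \ref{L_Acut}, each $K_j$ contains an $A$-cut $y_j$.

Let $y_j,\dots,y_k$ be those among these cuts that belong to one group, and let $H$ be the smallest interval containing $K_j,\dots,K_k$. Cutting at $y_j$ and $y_k$ gives $A(H)\le v+2\varepsilon$. Repeated use of Lemma \ref{L_product} then yields
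\[
D(H)-v\ge\sum_{i=j}^k\big(D(K_i)-v\big)-3(k-j)\varepsilon .
\]
The intervals $H$ are disjoint, and there are at most $N$ of them. Using them as a trial family gives $d_{v+\delta}(I)\ge d_v(I)-5n\varepsilon-N\delta$. Together with (\ref{alow}) this proves the lemma.
\end{proof}

\begin{theorem}\label{T_pot}
Let $I$ be $(n,u)$-regular.

1) For every $h\ge u$,
\[
|\Phi_u(I)-\Phi_h(I)|\le h-u+Cn\varepsilon\sqrt{1+h}.
\]

2) With maxima over the subintervals $J$ of $I$, the empty one included,
\begin{multline*}
\Big|A(I)-\max_J\Phi_u(J)\Big|+\Big|D(I)-\max_J\big(-\Phi_u(J)\big)\Big|\\
\le C\Big(u+\Gamma+n\varepsilon\sqrt{1+u+M(I)}\Big).
\end{multline*}
\end{theorem}

\begin{proof}
1) Let $h>u$, $k=\lceil\sqrt h\,\rceil$ and $\delta=(h-u)/k$. Sum (\ref{count}) over $v=u+\delta,\dots,u+k\delta$. Since $d_u(I)\le d_{u+\delta}(I)+n\delta$ and $d_{h+\delta}\le d_h$, we obtain
\begin{equation}\label{summed}
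d_u(I)-d_h(I)\le a_u(I')-a_h(I')+(h-u)+Cn\varepsilon\sqrt{1+h}.
\end{equation}
The case $I'=I$, together with its symmetric version, is the assertion.

2) By symmetry it suffices to treat $A$. Apply 1) to $J$ with $h=\max\{u,A(J)\}$. Since $a_h(J)=0$, this gives $\Phi_u(J)\le A(I)+Cn\varepsilon\sqrt{1+u+M(I)}$.

For the converse, let $I'$ be a nonempty union of consecutive blocks that maximizes $A(I')-2\varepsilon\cdot(\text{number of blocks of }I')$. Put $h=A(I')-2\varepsilon$, so that $h\ge A(I)-2n\varepsilon$. If $I'$ is a single block or $h\le u$, the empty $J$ is good enough. Otherwise let $I''$ be $I'$ without its two end blocks.

By maximality, any cell of $I''$ divides $I'$ into two parts with $A\le h$. Suppose that this cell is an $A$-cut of level $v\le h$. Then both parts have $A>v$, because otherwise (\ref{cut}) would give $A(I')\le h+\varepsilon$. In particular, $I''$ contains no $A$-cut of level $h$, so $d_h(I'')=0$ by Lemma \ref{L_Acut}. Moreover, the pair $I''\subset I'$ satisfies the additional assumption of Lemma \ref{L_count} at every level $v\le h$. Thus (\ref{summed}) holds for this pair with $-(h-u)$ in place of $+(h-u)$, and
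\[
a_u(I')-d_u(I'')\ge h-u-Cn\varepsilon\sqrt{1+h}.
\]
Finally, $d_u(I')\le d_u(I'')+2(u+\varepsilon+\Gamma)$ by (\ref{sub}). So $J=I'$ has the required property.
\end{proof}

\section{The contact process in a random environment}\label{S_random}

We return to Hypothesis A. The symbols $\mathbf P,\mathbf E$ refer to a given environment, and $\mathbb P,\mathbb E$ include the average over it. We write $f\asymp g$ if $f/g$ stays between two positive constants for all large values of the argument.

\begin{theorem}\label{T_main}
Let Hypothesis A hold and let $\lambda=\lambda_c$. There is a constant $\sigma\in[0,\infty)$ such that, under $\mathbb P$,
\begin{equation}\label{limlaw}
\frac{\log\tau_n}{\sqrt n}\ \Longrightarrow\ \sigma\max_{0\le s\le1}|B(s)|,\qquad n\to\infty,
\end{equation}
where $B$ is a standard Brownian motion. If $\sigma>0$, then
\begin{equation}\label{survival}
\mathbb P(\xi_t\ne\emptyset)\asymp(\log t)^{-\beta},\qquad\beta=\frac{3-\sqrt5}2 .
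\end{equation}
\end{theorem}

We first identify the scaling limit of the potential, and then solve the resulting Brownian problem.

The homogeneous process with recovery rate $1$ has its critical value in $[1/2,2]$; see \cite[Chapter VI]{Li85}. By comparison, $e^{-w}/2\le\lambda_c\le2e^w$. We consider only $\lambda\in[e^{-w}/4,4e^w]$ and divide all rates by $\max\{1,\lambda\}$. This change of the time unit does not affect the theorem. It places the rates in $[e^{-\Gamma},1]$ with $\Gamma=2w+2$.

A \emph{segment} of length $y-x$ is an interval $[x,y)$ with $x,y\in\mathbb Z$. Disjoint segments carry independent rates. For variables depending on $L$ we write $X\prec L^a$ if
\[
\|X\|_p\le C(p,\eta)\,\Gamma L^{a+\eta}\qquad\text{for all }p\ge1,\ \eta>0,\ L\ge1,
\]
with constants that depend neither on $\lambda$ nor on the law of the environment. This relation is preserved by taking the maximum of polynomially many variables.

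We also use an elementary fact. Let $0\le a<1$. If $|f(L+L')-f(L)-f(L')|\le K(L+L')^a$ for all $L,L'\ge1$, then
\begin{equation}\label{hyers}
|f(L)-cL|\le C(a)KL^a\qquad\text{for some }c .
\end{equation}
Indeed, $\lim_j2^{-j}f(2^jL)$ exists, is additive in $L$, and is this close to $f(L)$.

\begin{lemma}\label{L_boot}
Suppose that $M([0,L))\prec L^\alpha$ for some $\alpha\in[1/2,1]$. For a segment $J$ of length $l$ put $\Psi(J)=\Phi_{u(l)}(J)$, where $u(l)=\Gamma l^{6\alpha/7}$. Then, uniformly over segments $I$ and adjacent segments $J,K$ in $[0,L)$,
\begin{equation}\label{defect}
\Psi(J\cup K)-\Psi(J)-\Psi(K)\prec L^{6\alpha/7},
\end{equation}
\begin{equation}\label{repr}
A(I)-\max_{J\subset I}\Psi(J)\prec L^{6\alpha/7},\qquad
D(I)-\max_{J\subset I}\big(-\Psi(J)\big)\prec L^{6\alpha/7},
\end{equation}
the maxima being over segments. Moreover, there is $\mu\in\mathbb R$ such that, with $\alpha'=\max\{1/2,6\alpha/7\}$,
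\begin{equation}\label{mean}
\mathbb E\Psi([0,L))-\mu L\prec L^{6\alpha/7},\qquad\Psi([0,L))-\mu L\prec L^{\alpha'},
\end{equation}
\begin{equation}\label{lln}
A([0,L))-\mu^+L\prec L^{\alpha'},\qquad D([0,L))-\mu^-L\prec L^{\alpha'}.
\end{equation}
\end{lemma}

\begin{proof}
Divide a segment of length $l$ into $n\le l^{1/6}+1$ segments of length at most $\lceil l^{5/6}\rceil$. Since $5/6<6/7$, it is $(n,u(l))$-regular outside an event of probability $O(l^{-p})$, for every $p$. On the exceptional event we use the bound $C\Gamma l$ for $M$ and $|\Phi_v|$, which follows from (\ref{apriori}).

Note that $\varepsilon\le C\sqrt\Gamma\log^2(2L)$ and $1/6+\alpha/2\le6\alpha/7$. Theorem \ref{T_pot}, part 1), therefore gives $\Psi(J)-\Phi_{u(L)}(J)\prec L^{6\alpha/7}$ uniformly over segments $J\subset[0,L)$. Now (\ref{defect}) follows from (\ref{add}), and (\ref{repr}) follows from Theorem \ref{T_pot}, part 2). Restricting the maxima to segments costs at most $2(u(L)+\varepsilon+\Gamma)$, by (\ref{add}).

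The first relation in (\ref{mean}) follows from (\ref{defect}) and (\ref{hyers}). For the second, halve $[0,L)$ repeatedly down to segments of length one. Then $\Psi([0,L))$ is the sum of the values of $\Psi$ on these unit segments and of the differences (\ref{defect}) arising at each division. At depth $k$ there are at most $2^k$ differences, and they are independent. By the Marcinkiewicz--Zygmund inequality their centered sum has $p$-norm at most $C(p,\eta)\Gamma2^{k/2}(L2^{-k})^{6\alpha/7+\eta}$. The unit segments contribute at most $C(p)\Gamma\sqrt L$. Summing over $k$ proves (\ref{mean}). Finally, (\ref{lln}) follows from (\ref{repr}) and (\ref{mean}).
\end{proof}

\begin{corollary}\label{C_crit}
For $\lambda=\lambda_c$, Lemma \ref{L_boot} applies with $\alpha=1/2$ and $\mu=0$. For the corresponding $\Psi$ there is $\sigma\ge0$ such that
\begin{equation}\label{var}
\big|\operatorname{Var}\Psi([0,L))-\sigma^2L\big|\le C\Gamma^2L^{14/15},
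\end{equation}
with an absolute constant $C$.
\end{corollary}

\begin{proof}
By (\ref{apriori}), the lemma applies with $\alpha=1$ for every $\lambda$. The functions $A$ and $D$ are logarithms of mean absorption times of finite Markov chains, so they are continuous in the rates. By (\ref{mean}), $\mu(\lambda)$ is a uniform limit of continuous functions, and hence continuous.

Suppose that $\mu(\lambda)>0$. Apply Lemma \ref{L_surv}, part 1), to $[-L,L)$ with $s=\mu L/2$ and $g=\mu L/4$. By (\ref{lln}) the process dies out.

Suppose that $\mu(\lambda)<0$. Put $I_k=[-mk,mk)$ with $m=\lceil1/|\mu|\rceil$. By (\ref{lln}) and the Borel--Cantelli lemma, almost surely the assumption of Lemma \ref{L_surv}, part 2), holds for all large $k$. So the process survives with positive probability.

By continuity, $\mu(\lambda_c)=0$. By (\ref{lln}) the lemma now applies at $\lambda_c$ with $\alpha=6/7$. The new constant $\mu$ vanishes, again by (\ref{lln}), since $M$ grows sublinearly. Iterating, we reach $\alpha=1/2$ in five steps.

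For $\alpha=1/2$ we have $\Psi([0,L))\prec L^{1/2}$, and the difference in (\ref{defect}) is $\prec L^{3/7}$. Since $1/2+3/7<14/15$, we can apply (\ref{hyers}) to the variances. This gives (\ref{var}).
\end{proof}

From now on $\lambda=\lambda_c$, and $\Psi$ and $\sigma$ are those of Corollary \ref{C_crit}. In the rest of this section constants may depend on the law of the environment. For a function $V$ and a real interval $I$, let $A_V(I)$ and $D_V(I)$ be the maxima of $V(y)-V(x)$ and of $V(x)-V(y)$ over $x\le y$ in $I$.

\begin{lemma}\label{L_coupling}
The environment can be constructed from independent Brownian motions $W^+,W^-$ with variance parameter $\sigma^2$, and auxiliary variables independent of them, so that the following holds. Put $V(x)=W^+(x)$ and $V(-x)=-W^-(x)$ for $x\ge0$. There are events $\mathcal A_L$, with $\mathbb P(\mathcal A_L^c)=O(L^{-p})$ for every $p$, on which
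\begin{equation}\label{approx}
|A(I)-A_V(I)|+|D(I)-D_V(I)|\le L^{0.49}\qquad\text{for all }I=[x,y]\subset[-L,L].
\end{equation}
If $\sigma>0$, then $\mathcal A_L$ belongs to the $\sigma$-field $\mathcal F_{2L}$ generated by the auxiliary variables and by $W^\pm$ on $[0,2L]$.
\end{lemma}

\begin{proof}
Let $x_k=k^{20}$, and let $X_k$ be $\Psi([x_{k-1},x_k))$ minus its mean. By Skorokhod's embedding \cite[Appendix I]{HH}, we can realize $X_1+\dots+X_k$ as $B(T_k)$. Here $B$ is a standard Brownian motion, and the stopping times $T_k$ have independent increments with
\[
\mathbb E(T_k-T_{k-1})=\mathbb EX_k^2,\qquad\|T_k-T_{k-1}\|_p\le C(p)\|X_k\|_{2p}^2 .
\]
Sample the rates of the $k$th segment from their conditional law given $X_k$, using an auxiliary variable. Put $W^+(x)=B(\sigma^2x)$.

For any $\eta>0$, the following bounds hold outside an event of probability $O(k^{-p})$, for every $p$. By (\ref{var}) and the Marcinkiewicz--Zygmund inequality, $|T_i-\sigma^2x_i|\le k^{19.5+\eta}$ for all $i\le k$. Hence $|B(T_i)-W^+(x_i)|\le k^{9.75+\eta}$. By (\ref{defect}) and (\ref{mean}), $|\Psi([0,x_i))-B(T_i)|\le k^{1+60/7+\eta}$. Between $x_{i-1}$ and $x_i$, both $\Psi([0,x))$ and $W^+(x)$ vary by at most $k^{9.5+\eta}$. Altogether,
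\[
|\Psi([0,x))-W^+(x)|\le4k^{9.75+\eta},\qquad x\le x_k .
\]
Treat the negative half-line in the same way, and let $k$ be the least index with $x_k>L$. Since $9.75/20<0.49$, relations (\ref{defect}) and (\ref{repr}) give (\ref{approx}). If $\sigma>0$, we include in $\mathcal A_L$ the requirement $T_k\le2\sigma^2L$ on both sides, which makes it $\mathcal F_{2L}$-measurable.
\end{proof}

Assume now that $\sigma>0$. For $\rho>0$ let $\theta^\pm(\rho)$ be the first time at which the range of $W^\pm$ exceeds $\rho$. At this time $W^\pm$ is at its running maximum or at its running minimum. Put $\iota^\pm(\rho)=1$ in the first case and $\iota^\pm(\rho)=0$ in the second. Let $\mathcal G_\rho$ be generated by the two stopped paths, and define
\[
m^\pm(\rho)=-\min_{[0,\theta^\pm(\rho)]}W^\pm,\qquad\Delta(\rho)=m^+(\rho)+m^-(\rho)-\rho .
\]
We need three properties.

(a) The process $\Delta(c\,\cdot)/c$ has the same law as $\Delta$. By the gambler's ruin formula, $m^\pm(\rho)$ is uniform on $[0,\rho]$.

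(b) By the same formula, given $\mathcal G_\rho$, the process $\iota^\pm$ is constant on $[\rho,\rho']$ with probability $\rho/\rho'$. Thus $\iota^+$ and $\iota^-$ switch independently at rate $1/\rho$. The function $\Delta$ is continuous, with slope $1-\iota^+-\iota^-$.

(c) Replacing $W^\pm$ by $W^\pm(x_0+\cdot)-W^\pm(x_0)$ changes $m^\pm(\rho)$ by at most the range of $W^\pm$ on $[0,x_0]$. This follows from the identity
\[
m^\pm(\rho)=\sup_{x\ge0}\ \min\Big\{-\min_{[0,x]}W^\pm,\ \rho-\max_{[0,x]}W^\pm\Big\}.
\]

The next lemma is a version of the result of \cite{LMF,Ch} on the sign changes of the bottom of Sinai's valley. Since we need a conditional bound, we give a proof. It uses a martingale of Az\'ema--Yor type \cite{AY}.

\begin{lemma}\label{L_golden}
For $1\le a\le R$,
\[
\mathbb P(\Delta>0\text{ on }[a,R]\mid\mathcal G_a)\le C(a/R)^\beta,\qquad
\mathbb P(\Delta>0\text{ on }[1,R])\ge cR^{-\beta}.
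\]
\end{lemma}

\begin{proof}
Suppose that $\Delta(a)>0$, and let $\zeta$ be the first zero of $\Delta$ after $a$. Put $Y=\rho+\Delta(\rho)$, $f(y)=y^\beta$ and
\[
F(\rho)=f(Y)-\rho(\iota^++\iota^-)f'(Y)+\rho^2\iota^+\iota^-f''(Y).
\]
When $\iota^++\iota^-$ equals $0$, $1$ or $2$, the derivative of $F$ between switches is, respectively, $2f'$, $-\rho f''$ or $-2f'+2\rho f''$. In each case it is cancelled by the mean effect of the switches in (b). So $F(\rho\wedge\zeta)$ is a martingale.

Before $\zeta$ we have $\rho<Y\le2\rho$ and $F\le(2\rho)^\beta$. If $\iota^+\iota^-=0$, then $F\ge(1-\beta)\rho^\beta$. If $\iota^+\iota^-=1$, the equation $\beta^2-3\beta+1=0$ gives
\[
F=Y^{\beta-2}\,\Delta\,\big(Y+(1-2\beta)\rho\big)\ge0 .
\]
Only in this last state can $\Delta$ decrease to zero, so $F(\zeta)=0$ almost surely. Hence $\mathbb E[F(\rho);\zeta>\rho\mid\mathcal G_a]=F(a)$ for $\rho\ge a$. Taking $a=1$ and $\rho=R$ gives the lower bound.

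On $\{\zeta>3R\}$ the process $Y$ increases by more than $R$ on $[R,3R]$. So $\iota^+\iota^-=0$ on a subset of $[R,3R]$ of measure at least $R/2$. Integrating the martingale identity over $[R,3R]$ gives
\[
(1-\beta)R^\beta\,\frac R2\,\mathbb P(\zeta>3R\mid\mathcal G_a)\le2R(2a)^\beta .
\]
This implies the upper bound.
\end{proof}

\begin{lemma}\label{L_barrier}
There are $a_0,c,C>0$ such that, for $R\ge1$ and $R\ge a_0$ respectively,
\begin{align}
\mathbb P\big(\Delta(\rho)>-2\rho^\gamma\text{ for all }\rho\in[1,R]\big)&\le CR^{-\beta},\label{up}\\
\mathbb P\big(\Delta(\rho)>\rho^\gamma\text{ for all }\rho\in[a_0,R]\big)&\ge cR^{-\beta}.\label{down}
\end{align}
\end{lemma}

\begin{proof}
It suffices to take $R=2^k$. Let $\Delta_j$ be the minimum of $\Delta$ on $[2^{j-1},2^j]$. By (a), $\Delta(2^{j-1})$ has a density bounded by $2^{1-j}$. By (b), the difference $\Delta_j-\Delta(2^{j-1})$ is one of four functions of the later switches, and these switches are independent of $\mathcal G_{2^{j-1}}$. So $\mathbb P(|\Delta_j|\le y)\le Cy2^{-j}$. Put $\rho_j=2^{\gamma j-1}$. Restarting $W^\pm$ at $\theta^\pm(\rho_j)$ and using (c), we get
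\begin{equation}\label{small}
\mathbb P\big(|\Delta_j|\le2\cdot2^{\gamma j}\mid\mathcal G_{\rho_j}\big)\le C2^{-(1-\gamma)j}.
\end{equation}

Let $E$ be the event in (\ref{up}) and put $Q(R)=R^\beta\mathbb P(E)$, with $\mathbb P(E)=1$ for $R<1$. Let $E_j$ be the part of $E$ on which $j$ is the last index in $\{1,\dots,k\}$ with $\Delta_j\le2\cdot2^{\gamma j}$. On $E_j$ the condition defining $E$ holds up to $\rho_j$, the event in (\ref{small}) occurs, and $\Delta>0$ on $[2^j,R]$ if $j<k$. By Lemma \ref{L_golden},
\begin{equation}\label{Ej}
\mathbb P(E_j)\le CR^{-\beta}\,2^{-(1-\gamma)(1-\beta)j}\,Q(\rho_j).
\end{equation}
On $E\setminus\bigcup_jE_j$ we have $\Delta>0$ on $[1,R]$. So the numbers $Q_k=\sup_{R\le2^k}Q(R)$ satisfy
\[
Q_k\le C+C\sum_{j=1}^k2^{-(1-\gamma)(1-\beta)j}Q_{j-1}.
\]
By the discrete Gronwall inequality they are bounded, which is (\ref{up}).

For (\ref{down}), remove the events $E_j$ with $j>j_0$ from $\{\Delta>0\text{ on }[1,R]\}$, and put $a_0=2^{j_0}$. By (\ref{Ej}) and Lemma \ref{L_golden}, the remainder has probability at least $cR^{-\beta}$ if $j_0$ is large.
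\end{proof}

\begin{proof}[Proof of Theorem \ref{T_main}]
By (\ref{basic}), $\mathbf P(|\log\tau_n-D([0,n))|>x)\le2e^{-x}$. So (\ref{limlaw}) follows from (\ref{approx}), Brownian scaling, and L\'evy's identity in law between $\max_{s\le\cdot}B(s)-B$ and $|B|$.

Let $\sigma>0$. By monotonicity in $t$, it suffices to prove (\ref{survival}) for $t=e^R$ with $R=2^k$. Put $I(\rho)=[-\theta^-(\rho),\theta^+(\rho)]$, and let $h^\pm(\rho)$ be the largest descent of $W^\pm$ on $[0,\theta^\pm(\rho)]$. Considering separately the pairs of points on one side of $0$ and on opposite sides, we find
\begin{equation}\label{geometry}
\begin{aligned}
D_V(I(\rho))&=\max\{\rho+\Delta(\rho),\,h^+(\rho),\,h^-(\rho)\},\\
A_V(I(\rho))&\le\max\{\rho,\,\rho-\Delta(\rho)\}.
\end{aligned}
\end{equation}

\emph{Good scales.} Put $L_j=2^{2.001j}$. Let $G_j$ be the event that
\begin{itemize}
\item $\mathcal A_{L_j}$ occurs and $\theta^\pm(2^j)<L_j$;
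\item $W^\pm$ oscillate by less than $2^{0.998j}$ on each subinterval of $[0,L_j]$ of length $2^{1.995j}$.
\end{itemize}
Then $G_j\in\mathcal F_{2L_j}$, and $\mathbb P(G_j^c)=O(2^{-pj})$ for every $p$. On $G_j$ the error in (\ref{approx}) is at most $2^{0.981j}$.

Let $H_j$ be the event that $\Delta(\rho)>-\rho^\gamma$ for all $\rho\in(2^j,R]$. We claim that
\begin{equation}\label{decouple}
\mathbb P(G\cap H_j)\le C2^j\,\mathbb P(G)^{1/2}R^{-\beta}\qquad\text{for all }G\in\mathcal F_{2L_j}.
\end{equation}
Let $Z$ be the sum of the ranges of $W^\pm$ on $[0,2L_j]$, and put $b=\max\{2^{j+1},Z^{1/\gamma}\}$. Let $\tilde\Delta$ be built from the motions restarted at $2L_j$; it is independent of $\mathcal F_{2L_j}$. By (c), $H_j$ implies $\tilde\Delta(\rho)>-2\rho^\gamma$ on $[b,R]$. By scaling and (\ref{up}), this has conditional probability at most $C(b/R)^\beta$. Since $\|b^\beta\|_2\le C2^j$, the Cauchy--Schwarz inequality gives (\ref{decouple}).

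\emph{Lower bound.} Fix a large $j_0$ with $2^{j_0}\ge a_0$. By (\ref{down}) and (\ref{decouple}), the event in (\ref{down}) occurs together with all $G_j$, $j_0\le j\le k$, with probability at least
\[
R^{-\beta}\Big(c-C\sum_{j\ge j_0}2^j\,\mathbb P(G_j^c)^{1/2}\Big)\ge\frac c2R^{-\beta}.
\]
In this case (\ref{approx}) and (\ref{geometry}) give, for every integer $i\in[2^{j_0},R]$,
\[
A(I(i))\le i+2i^{0.981},\qquad D(I(i))\ge i+i^\gamma-2i^{0.981}.
\]
By Lemma \ref{L_surv}, part 2), $\mathbf P(\xi_t\ne\emptyset)$ is then bounded below by a constant depending only on $j_0$.

\emph{Upper bound.} Let $j\le k$ be large. Suppose that $G_j$ occurs and that $\Delta(\rho)\le-\rho^\gamma$ for some $\rho\in[2^{j-1},2^j]$. Put $g=2^{0.99j}$. We show that
\begin{equation}\label{screen}
\mathbf P(\xi_t\ne\emptyset)\le3e^{-g/4}.
\end{equation}
By (b), the set
\[
S=\big\{\rho'\le\rho:\ \Delta(\rho')\le-\rho^\gamma/2,\ \iota^+(\rho')=\iota^-(\rho')=1\big\}
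\]
has measure at least $\rho^\gamma/2$. Its points satisfy $\rho'\ge|\Delta(\rho')|\ge\rho^\gamma/2$.

Let $\rho'\in S$ and $h^\pm(\rho')>\rho'-g$. Then $W^\pm$ has a completed excursion below its running maximum whose depth lies in $(\rho'-g,\rho']$. This depth exceeds $2^{0.998j}$. On $G_j$ each of the two motions has at most $2^{0.006j}$ excursions this deep in $[0,L_j]$. So such points $\rho'$ form a set of measure at most $2\cdot2^{0.006j}g<\rho^\gamma/2$.

Choose any other $\rho'\in S$. By (\ref{geometry}), $D_V(I(\rho'))\le\rho'-g$. Both halves of $I(\rho')$ have $A_V=\rho'$, because $\iota^\pm(\rho')=1$. Now (\ref{screen}) follows from (\ref{approx}) and Lemma \ref{L_surv}, part 1), applied with $s=\rho'-g/2\le R$ and with $g/4$ in place of $g$.

Fix $j_1$ such that (\ref{screen}) is valid for $j>j_1$. Either $H_{j_1}$ occurs, or there is a last $j\in(j_1,k]$ such that $\Delta(\rho)\le-\rho^\gamma$ somewhere on $[2^{j-1},2^j]$. In the second case $H_j$ occurs. By (\ref{decouple}) and (\ref{screen}),
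\[
\mathbb P(\xi_t\ne\emptyset)\le CR^{-\beta}\Big(2^{j_1}+\sum_{j>j_1}2^j\big(\mathbb P(G_j^c)^{1/2}+\exp(-2^{0.99j}/4)\big)\Big).
\]
The series converges, and (\ref{survival}) is proved.
\end{proof}

\section{The case of strong disorder}\label{S_strong}

It remains to give a condition under which $\sigma>0$. When the rates are widely spread, the potential is close to the random walk with steps $\log(r_x/\lambda b_x)$, and this determines $\sigma$ to leading order.

\begin{theorem}\label{T_strong}
Let Hypothesis A hold, and let $s$ be the standard deviation of $\log(r_0/b_0)$. There is an absolute constant $C_*$ such that
\[
|\sigma-s|\le C_*(1+w)^{0.99}.
\]
In particular, if $s>C_*(1+w)^{0.99}$, then the limit in (\ref{limlaw}) is nondegenerate, (\ref{survival}) holds, and the critical process dies out almost surely.
\end{theorem}

\begin{remark}
Let $(U,U')$ be any random vector in $[0,1]^2$ such that $U-U'$ is not constant, and let $(r_0,b_0)=(e^{-wU},e^{-wU'})$. Then $s$ is proportional to $w$, so the theorem applies for all large $w$. This includes the model of \cite{BDS}, with a constant infection rate and two recovery rates taken with given probabilities, once the ratio of these two rates is large.
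\end{remark}

\begin{remark}
By time reversal, (\ref{survival}) also gives the order of the mean density at time $t$ of the process started with all sites occupied.
\end{remark}

\begin{remark}
The simulations in \cite{VD} suggest that (\ref{pred}) holds for weak disorder as well. By Theorem \ref{T_main}, this is equivalent to $\sigma>0$. That question, and the exponents describing the approach $\lambda\to\lambda_c$, are not settled here.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T_strong}]
On a single site, $\Phi_0$ equals the logarithm of its rate. On a single edge, it equals minus the logarithm of its rate. By (\ref{add}), $\Phi_0([0,L))$ differs from
\[
S_L=\sum_{x=0}^{L-1}\log\frac{r_x}{\lambda_cb_x}
\]
by at most $2L\varepsilon$. The segment $[0,L)$ is $(2L,0)$-regular, with single cells as blocks. Apply Theorem \ref{T_pot}, part 1), with $u=0$ and $h=\Gamma L^{3/7}$. In every environment,
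\[
|\Psi([0,L))-S_L|\le\Gamma L^{3/7}+CL^{3/2}\sqrt\Gamma\,\log^2(\Gamma L).
\]
The standard deviation of $S_L$ is $s\sqrt L$. By (\ref{var}), that of $\Psi([0,L))$ is within $C\Gamma L^{7/15}$ of $\sigma\sqrt L$. Hence
\[
|\sigma-s|\le C\Gamma L^{-1/30}+CL\sqrt\Gamma\,\log^2(\Gamma L),
\]
with absolute constants. Take $L=\lceil\Gamma^{0.45}\rceil$ and recall that $\Gamma=2w+2$.
\end{proof}

\end{document}
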